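\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GT}{\mathbb{GT}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\len}{len}

\title[Macdonald polynomials and boundaries]{Macdonald polynomials and boundaries of Gelfand--Tsetlin graphs with arbitrary weights}
\author{Claude}
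\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gelfand--Tsetlin graph whose cotransition probabilities come from Macdonald polynomials, with any $q,t\in(-1,1)$, evaluated at an arbitrary sequence of positive numbers $a_1,a_2,\ldots$. When $\sum_i\min(a_i,1/a_i)$ diverges we determine the boundary completely: the extreme coherent systems are multiplicative and are given by two Macdonald-positive specializations and an integer. For $a_i=1$ this is the Macdonald version of the Edrei--Voiculescu theorem.

When the series converges, we show that the boundary maps onto a set of infinite signatures. We prove that this map is bijective for all weights if $q=t$, and for all $q,t$ under a separation condition which every geometric progression of ratio other than $1$ satisfies. This contains the parametrizations found by Gorin, Cuenca, Olshanski, Cuenca--Gorin and Van Peski.
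\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Macdonald polynomials.}

Let $\GT_n$ be the set of \emph{signatures} $\lambda=(\lambda_1\ge\cdots\ge\lambda_n)\in\Z^n$. The \emph{Macdonald polynomials} $P_\lambda(x_1,\ldots,x_n)$, $\lambda\in\GT_n$, are a basis of the symmetric Laurent polynomials. They depend on two parameters, and throughout the paper
\[
q,t\in(-1,1).
\]
One obtains the Schur polynomials at $q=t$, the Hall--Littlewood polynomials at $q=0$, and the $q$-Whittaker polynomials at $t=0$. The \emph{skew} polynomials are the coefficients in
\begin{equation}\label{eq:skew}
P_\nu(x_1,\ldots,x_n)=\sum_{\lambda\in\GT_k}P_{\nu/\lambda}(x_{k+1},\ldots,x_n)\,P_\lambda(x_1,\ldots,x_k).
\end{equation}
They are symmetric and have nonnegative coefficients.

\subsection{Branching graphs from Macdonald polynomials.}

Fix a sequence $a=(a_1,a_2,\ldots)$ of positive numbers, called \emph{weights}. For a finite set of indices $S$, write $a_S=(a_j)_{j\in S}$ and $\GT_S=\GT_{|S|}$. For $T\subset S$ define the \emph{links}
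\begin{equation}\label{eq:links}
L^S_T(\nu,\lambda)=P_{\nu/\lambda}(a_{S\setminus T})\frac{P_\lambda(a_T)}{P_\nu(a_S)},\qquad \nu\in\GT_S,\ \lambda\in\GT_T.
\end{equation}
By \eqref{eq:skew} these matrices are stochastic and $L^S_TL^T_U=L^S_U$. With $[n]=\{1,\ldots,n\}$, let $\G(a)$ be the graded graph with levels $\GT_n$ and cotransition probabilities $L^{[n+1]}_{[n]}$. A \emph{coherent system} is a sequence of probability measures $M_n$ on $\GT_n$ with $M_{n+1}L^{[n+1]}_{[n]}=M_n$. The \emph{boundary} $\partial\G(a)$ is the set of extreme coherent systems. A coherent system gives a measure $M_S=M_nL^{[n]}_S$ for each finite $S$, so the boundary does not depend on the order of the weights.

For $q=t$ and $a_i=1$, the boundary is the set of extreme characters of $U(\infty)$. It is described by the theorem of Edrei \cite{Edr} and Voiculescu \cite{Voi} (see also \cite{Boy,VK}), and depends on countably many continuous parameters. Okounkov and Olshanski \cite{OO} obtained the same picture in the Jack limit $q,t\to1$.

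A very different answer appears for the \emph{principal} weights $a_i=t^{\pm(i-1)}$, where the boundary consists of infinite signatures. This was shown by Gorin \cite{Gor12} for $q=t$, by Cuenca \cite{Cue} for $t=q^k$ with $k\in\Z_{\ge1}$, by Olshanski \cite{Ols21} for all $q,t\in(0,1)$, and by Van Peski \cite{VP} for $q=0$. Cuenca and Gorin \cite{CG} treated $q=t$ with a two-sided geometric progression. These works rest on exact formulas that are special to principal weights. For the Young graph with Macdonald multiplicities, the boundary was found by Matveev \cite{Mat}, and the matching law of large numbers was recently proved by Gorin \cite{Gor26}. We know of no description of $\partial\G(a)$ for $q\neq t$ and non-principal weights, even for $a_i=1$.

We show that the choice between the two kinds of answer is made by the series
\begin{equation}\label{eq:series}
\sum_i\eps(a_i),\qquad\text{where }\eps(u):=\min(u,1/u).
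\end{equation}

\subsection{The divergent case.}

A \emph{Thoma triple} $\omega=(\alpha,\beta,\gamma)$ consists of summable sequences $\alpha_1\ge\alpha_2\ge\cdots\ge0$ and $\beta_1\ge\beta_2\ge\cdots\ge0$ and a number $\gamma\ge0$. With $(u;q)_\infty=\prod_{k\ge0}(1-uq^k)$, put
\[
H_\omega(x)=e^{\gamma x}\prod_{i\ge1}\frac{(t\alpha_ix;q)_\infty}{(\alpha_ix;q)_\infty}\,(1+\beta_ix).
\]
Let $\Omega(a)$ be the set of $(d,\omega^+,\omega^-)$, with $d\in\Z$ and $\omega^\pm$ Thoma triples, such that
\begin{equation}\label{eq:Omega}
\alpha_1^-<a_j<1/\alpha_1^+\ \text{ for all }j,\qquad \beta_1^+\le1/a_1,\qquad\beta_1^-<a_1 .
\end{equation}
The conditions on $\beta^\pm$ are only a normalization, which removes the ambiguity caused by the identity $1+\beta x=\beta x(1+\beta^{-1}x^{-1})$. Our main result is the following.

\begin{thm}\label{thm:div}
Let $q,t\in(-1,1)$, and let $a$ be any positive sequence for which \eqref{eq:series} diverges. Then $\partial\G(a)$ is in bijection with $\Omega(a)$. The coherent system corresponding to $(d,\omega^+,\omega^-)$ is determined by
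\begin{equation}\label{eq:mult}
\sum_{\lambda\in\GT_n}M_n(\lambda)\frac{P_\lambda(x_1,\ldots,x_n)}{P_\lambda(a_1,\ldots,a_n)}=\prod_{i=1}^n\frac{\Phi(x_i)}{\Phi(a_i)},
\end{equation}
where
\begin{equation}\label{eq:Phi}
\Phi(x)=x^d\,H_{\omega^+}(x)\,H_{\omega^-}(1/x).
\end{equation}
\end{thm}

No regularity of the weights is assumed. The theorem applies to $a_i=1$, to $a_i=1/i$, and to sequences that accumulate at both $0$ and $\infty$. Its hypothesis cannot be weakened: the conclusion fails for every sequence for which \eqref{eq:series} converges (Remark~\ref{rmk:sharp}).

\subsection{The convergent case.}\label{subsec:conv}

If \eqref{eq:series} converges, we may list the weights in weakly decreasing order as $(a_j)_{j\in J}$, where $J$ is one of $\Z_{\ge1}$, $\Z_{\le0}$, $\Z$, and
\[
\sum_{j\in J,\ j\ge1}a_j+\sum_{j\in J,\ j\le0}a_j^{-1}<\infty .
\]
Let $\GT_J$ be the set of weakly decreasing integer sequences $(\mu_j)_{j\in J}$. For a finite interval $S\subset J$, we label the parts of a signature in $\GT_S$ by the elements of $S$. A coherent system \emph{has limit} $\mu\in\GT_J$ if, for each $i\in J$, we have $M_S\{\lambda:\lambda_i=\mu_i\}\to1$ as the interval $S$ increases to $J$.

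For $m\in\Z$ and a finite interval $W=[k,l]\subset J$, put
\[
\Psi_m=\sum_{\substack{i,j\in J\\ i\le m<j}}\frac{a_j}{a_i-a_j}\in[0,\infty],\qquad\Psi(W)=\Psi_{k-1}+\Psi_l .
\]
Call the weights \emph{separated} if $\Psi(W)$ stays bounded along some sequence of intervals increasing to $J$. This holds, for example, if $\sup_ja_{j+1}/a_j<1$.

\begin{thm}\label{thm:conv}
Let $q,t\in(-1,1)$ and suppose that \eqref{eq:series} converges.
\begin{enumerate}
\item Every extreme coherent system has a limit, and the resulting map $\partial\G(a)\to\GT_J$ is surjective.
\item If $q=t$, or if the weights are separated, this map is a bijection. The system corresponding to $\mu$ is given on finite intervals $W\subset J$ by
\begin{equation}\label{eq:limit}
M^\mu_W(\lambda)=\lim_{S\uparrow J}L^S_W(\mu|_S,\lambda).
\end{equation}
\end{enumerate}
\end{thm}

The two theorems determine the boundary for all weights when $q=t$. They also settle all geometric progressions for all $q,t$.

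\begin{cor}
Let $q,t\in(-1,1)$ and $a_i=r^{i-1}$ with $r>0$. The boundary is parametrized by infinite weakly decreasing integer sequences if $r<1$, by $\Omega(1,1,\ldots)$ if $r=1$, and by infinite weakly increasing integer sequences if $r>1$.
\end{cor}

The parametrization in \cite[Theorem 1.1]{VP} is the case $q=0$, $r=t$. For principal weights, the papers cited above also give formulas for the extreme systems that are more explicit than \eqref{eq:limit}.

One case is left open. If $q\ne t$ and \eqref{eq:series} converges but the weights are not separated, as for $a_j=j^{-2}$, we prove surjectivity in Theorem~\ref{thm:conv} but not injectivity. We expect the map to be injective there as well.

\subsection{Proof methods.}

For general weights there is no closed formula for $P_\nu(a_S)$, and we do not compute asymptotics of the links. Theorem~\ref{thm:div} is proved in two independent steps.

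The first step shows that extreme systems have the product form \eqref{eq:mult}. For constant weights this is the usual argument behind de Finetti's theorem and the Vershik--Kerov ring theorem. For signatures with parts in $\{0,1\}$ it is a weighted de Finetti theorem, in which the series \eqref{eq:series} already appears; see \cite{Lau,BCRT}. In general we use a martingale argument. The $n$th weight can exchange a box with the first at a rate of order at least $\eps(a_n)$, while the increments of a bounded martingale are square-summable. If \eqref{eq:series} diverges, tail events therefore cannot detect such exchanges. We use the resampling of one row of a Gelfand--Tsetlin pattern to interchange two weights, as in \cite{PS}.

The second step classifies the possible $\Phi$. We take a Wiener--Hopf factorization of $\Phi$, show that each factor is Macdonald-positive, and apply Matveev's theorem. Positivity comes from a Macdonald version of the limit theorem for Toeplitz minors of \cite{BD,TW}.

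Both theorems rely on the fact that local changes of a pattern change its Macdonald weight by a bounded factor. Bounds of this kind are also central in \cite{Mat,Gor26}.

\subsection{Outline.}

Section~\ref{sec:prelim} collects the facts about Macdonald polynomials that we quote, and Section~\ref{sec:est} proves estimates for skew polynomials. We prove multiplicativity in Section~\ref{sec:mult} and complete the proof of Theorem~\ref{thm:div} in Section~\ref{sec:div}. Theorem~\ref{thm:conv} is proved in Section~\ref{sec:conv}.

\section{Macdonald polynomials}\label{sec:prelim}

The formulas below are from \cite[Chapter VI]{Mac}; see also \cite[Section 2]{BC}. Throughout, $c$ and $C$ are positive constants that depend only on $q,t$ and may change from line to line. We write $|\lambda|=\sum_i\lambda_i$, let $\be_i$ be the $i$th unit vector, and take $0^0=1$.

\subsection{Branching and Pieri rules.}

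The function $f(u)=(tu;q)_\infty/(qu;q)_\infty$ is smooth and positive on $[-1,1]$, and $f(0)=1$. Hence
\begin{equation}\label{eq:f}
|\log f(u)|\le C|u|\qquad\text{for }u\in[-1,1].
\end{equation}
For $\lambda\in\GT_n$ and $\kappa\in\GT_{n-1}$, write $\kappa\prec\lambda$ if $\lambda_i\ge\kappa_i\ge\lambda_{i+1}$ for all $i$. The branching rule says that $P_{\lambda/\kappa}(y)$ vanishes unless $\kappa\prec\lambda$, in which case it equals $\psi_{\lambda/\kappa}y^{|\lambda|-|\kappa|}$ with
\begin{equation}\label{eq:psi}
\psi_{\lambda/\kappa}=\prod_{1\le i\le j\le n-1}
\frac{f(q^{\kappa_i-\kappa_j}t^{j-i})\,f(q^{\lambda_i-\lambda_{j+1}}t^{j-i})}{f(q^{\lambda_i-\kappa_j}t^{j-i})\,f(q^{\kappa_i-\lambda_{j+1}}t^{j-i})}>0 .
\end{equation}
From this one reads off the symmetries
\begin{equation}\label{eq:symm}
P_{\lambda+(1,\ldots,1)}(x)=x_1\cdots x_nP_\lambda(x),\qquad P_\lambda(x_1^{-1},\ldots,x_n^{-1})=P_{(-\lambda_n,\ldots,-\lambda_1)}(x).
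\end{equation}

For lists of variables $X,Y$, put
\[
\Pi(Y;X^{-1})=\prod_{x\in X,\,y\in Y}\frac{(ty/x;q)_\infty}{(y/x;q)_\infty}=\exp\Big(\sum_{x,y}\sum_{k\ge1}\frac{1-t^k}{1-q^k}\frac{(y/x)^k}{k}\Big).
\]
If $0<y<x$ for all $x\in X$ and $y\in Y$, then
\begin{equation}\label{eq:Pi}
0\le\log\Pi(Y;X^{-1})\le C\sum_{x,y}\frac{y}{x-y}.
\end{equation}
Let $X=(x_1,\ldots,x_m)$ and $\lambda\in\GT_m$. Inverting the variables in the one-row Pieri rule \cite[VI (6.24) and VI.6, Example 2]{Mac} by means of \eqref{eq:symm} gives
\begin{equation}\label{eq:pieri}
\Pi(y;X^{-1})P_\lambda(X)=\sum_\kappa\chi_{\lambda/\kappa}\,y^{|\lambda|-|\kappa|}P_\kappa(X).
\end{equation}
The sum is over $\kappa\in\GT_m$ with $\lambda_1\ge\kappa_1\ge\lambda_2\ge\cdots\ge\lambda_m\ge\kappa_m$, and
\begin{equation}\label{eq:chi}
\chi_{\lambda/\kappa}=\psi_{\lambda/(\kappa_1,\ldots,\kappa_{m-1})}\prod_{i=1}^m\frac{f(q^{\kappa_i-\kappa_m}t^{m-i})}{f(q^{\lambda_i-\kappa_m}t^{m-i})}.
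\end{equation}
In particular $\chi_{\lambda/\lambda}=1$.

\subsection{Positive specializations.}

Let $\Lambda=\R[p_1,p_2,\ldots]$ be the ring of symmetric functions. A \emph{specialization} is a homomorphism $\rho:\Lambda\to\R$, written $g\mapsto g(\rho)$.

\begin{thm}[Matveev \cite{Mat}]\label{thm:matveev}
Let $q,t\in(-1,1)$. A specialization $\rho$ satisfies $P_\lambda(\rho)\ge0$ for all partitions $\lambda$ if and only if
\[
\exp\Big(\sum_{k\ge1}\frac{1-t^k}{1-q^k}\frac{p_k(\rho)}{k}x^k\Big)=H_\omega(x)
\]
as power series, for some Thoma triple $\omega$.
\end{thm}

For $k\ge2$, the coefficient of $x^k/k$ in $\log H_\omega$ is $\frac{1-t^k}{1-q^k}\sum_i\alpha_i^k+(-1)^{k-1}\sum_i\beta_i^k$. Considering odd and even $k\to\infty$, we see that $\log H_\omega$ has radius of convergence $1/\max(\alpha_1,\beta_1)$, and that the parameters can be recovered one after another. Thus $H_\omega$ determines $\omega$.

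Call a formal Laurent series in $x_1,\ldots,x_n$ \emph{$P$-positive} if it equals $\sum_{\lambda\in\GT_n}\phi(\lambda)P_\lambda$ with all $\phi(\lambda)\ge0$. The Pieri rules \cite[VI (6.24)]{Mac} have nonnegative coefficients, so $P_\lambda\prod_iH_\omega(x_i)$ is $P$-positive when $\omega$ consists of a single $\alpha$ or a single $\beta$. Taking products and coefficientwise limits extends this to every $\omega$. By \eqref{eq:symm}, $P_\lambda\prod_iH_\omega(1/x_i)$ is $P$-positive too.

\subsection{Scalar products.}

Macdonald's scalar product $\langle\cdot,\cdot\rangle$ on $\Lambda$ makes the monomials in the $p_k$ orthogonal, with
\[
\Big\|\prod_kp_k^{m_k}\Big\|^2=\prod_km_k!\Big(k\frac{1-q^k}{1-t^k}\Big)^{m_k}.
\]
Let $\langle g,h\rangle_n$ be the integral of $g\bar h$ over the unit torus in $\mathbb C^n$ against the probability density proportional to $\prod_{i\ne j}(x_i/x_j;q)_\infty/(tx_i/x_j;q)_\infty$. The $P_\lambda$ indexed by partitions are orthogonal for $\langle\cdot,\cdot\rangle$, and those indexed by $\GT_n$ are orthogonal for $\langle\cdot,\cdot\rangle_n$. For a partition $\lambda$ with $\len(\lambda)\le n$,
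\begin{equation}\label{eq:norm}
\langle P_\lambda,P_\lambda\rangle_n=N_n(\lambda)\langle P_\lambda,P_\lambda\rangle,\qquad N_n(\lambda)=\prod_{i=1}^n\frac{f(t^{n-i})}{f(q^{\lambda_i}t^{n-i})};
\end{equation}
see \cite[VI.9, (9.5) and Example 1]{Mac}. If $\len(\lambda)>n$, then $P_\lambda$ vanishes in $n$ variables and we set $N_n(\lambda)=0$. By \eqref{eq:f}, we have $0\le N_n(\lambda)\le C$, and $N_n(\lambda)\to1$ as $n\to\infty$ for each fixed $\lambda$.

\section{Estimates for skew Macdonald polynomials}\label{sec:est}

\subsection{Two variables.}

Let $\nu\in\GT_{k+1}$ and $\sigma\in\GT_{k-1}$, and suppose that some $\xi$ satisfies $\sigma\prec\xi\prec\nu$. These $\xi$ form a box $I_1\times\cdots\times I_k$ of integer points, where
\[
I_i=[\max(\nu_{i+1},\sigma_i),\ \min(\nu_i,\sigma_{i-1})],\qquad\sigma_0=+\infty,\quad\sigma_k=-\infty .
\]
For $u>0$, let $\mathsf p=\mathsf p_{\nu,\sigma,u}$ be the probability measure on this box with
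\[
\mathsf p(\xi)\propto\psi_{\nu/\xi}\,\psi_{\xi/\sigma}\,u^{|\xi|}.
\]
In this subsection $\xi$ has law $\mathsf p$. We write $u_+=\min(1,u)$ and $u_-=\min(1,1/u)$, so that $u_+u_-=\eps(u)$. The constants below do not depend on $k,\nu,\sigma,u$.

\begin{lem}\label{lem:local}
The conditional law of $\xi_i$ given the other coordinates has density between $c$ and $C$ with respect to the probability measure on $I_i$ with masses proportional to $u^r$, $r\in I_i$. Changing the value of $\xi_j$, $j\neq i$, multiplies this conditional law by a function whose logarithm is at most $C|t|^{|i-j|-1}$ in absolute value.
\end{lem}

\begin{proof}
Expand $\psi_{\nu/\xi}\psi_{\xi/\sigma}$ by \eqref{eq:psi}. For each $s\ge0$, a bounded number of the factors $f(q^{\bullet}t^s)^{\pm1}$ involve $\xi_i$. Only two factors involve both $\xi_i$ and $\xi_j$, and they have $s=|i-j|$ and $s=|i-j|-1$. All exponents of $q$ are nonnegative, so both claims follow from \eqref{eq:f}.
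\end{proof}

\begin{lem}\label{lem:var}
We have $\Var|\xi|\ge c\,\eps(u)\,\#\{i:|I_i|\ge2\}$. If $u=1$, then $\Var|\xi|\ge c\sum_i(|I_i|-1)$.
\end{lem}

\begin{proof}
Let $m_i$ and $v_i$ be the conditional mean and variance of $\xi_i$ given the other coordinates. Put $g_i=\xi_i-m_i$ and $V_i=\E g_i^2=\E v_i$. The variable $g_i$ is orthogonal to every function that does not depend on $\xi_i$. Hence $\E[g_i|\xi|]=V_i$, and for $j\ne i$,
\[
\E[g_ig_j]=-\E[g_i(m_j-\tilde m_j)],
\]
where $\tilde m_j$ is $m_j$ evaluated with $\xi_i$ replaced by $\min I_i$. If a law is multiplied by a density $\varrho$, its mean changes by at most $\sup|\varrho-1|$ times its standard deviation. So Lemma~\ref{lem:local} gives $|m_j-\tilde m_j|\le C|t|^{|i-j|-1}\sqrt{v_j}$, and therefore $|\E[g_ig_j]|\le C|t|^{|i-j|-1}\sqrt{V_iV_j}$. Summing, $\E(\sum_ig_i)^2\le C\sum_iV_i$. By the Cauchy--Schwarz inequality,
\[
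\Big(\sum_iV_i\Big)^2=\operatorname{Cov}\Big(|\xi|,\sum_ig_i\Big)^2\le C\Var|\xi|\,\sum_iV_i ,
\]
so $\Var|\xi|\ge c\sum_iV_i$.

By Lemma~\ref{lem:local}, $V_i$ is at least $c$ times the variance of the geometric law on $I_i$ with ratio $u$. If $|I_i|\ge2$, that law has no atom larger than $1/(1+\eps(u))$, so its variance is at least $\eps(u)/8$. If $u=1$, its variance is $(|I_i|^2-1)/12\ge(|I_i|-1)/4$.
\end{proof}

Define
\begin{equation}\label{eq:D}
D(\xi)=1+u_+\,\#\{i:\xi_i<\max I_i\}+u_-\,\#\{i:\xi_i>\min I_i\}.
\end{equation}

\begin{lem}\label{lem:dir}
We have $\E D(\xi)\le1+C\Var|\xi|$. For every function $h$ on the box,
\begin{equation}\label{eq:dir}
\Var h(\xi)\ge c\,u_+\,\E\bigg[\frac1{D(\xi)}\sum_{i:\ \xi_i<\max I_i}\big(h(\xi+\be_i)-h(\xi)\big)^2\bigg].
\end{equation}
\end{lem}

\begin{proof}
Coordinates with $|I_i|=1$ do not contribute to $D$. For the others, Lemma~\ref{lem:local} gives $\Pr(\xi_i<\max I_i)\le Cu_-$ and $\Pr(\xi_i>\min I_i)\le Cu_+$. The first claim now follows from Lemma~\ref{lem:var}.

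For the second, assume $\E h=0$ and bound each square by $2h(\xi)^2+2h(\xi+\be_i)^2$. After multiplication by $u_+$, the terms $2h(\xi)^2$ contribute at most $2\E h^2$, by the definition of $D$. For the remaining terms put $\xi'=\xi+\be_i$. We have $u_+\mathsf p(\xi)\le Cu_-\mathsf p(\xi')$ by Lemma~\ref{lem:local}, and $D(\xi')\le D(\xi)+1\le2D(\xi)$. So these terms contribute at most
\[
C\sum_{\xi'}\mathsf p(\xi')h(\xi')^2\,\frac{u_-\#\{i:\xi'_i>\min I_i\}}{D(\xi')}\le C\,\E h^2 .\qedhere
\]
\end{proof}

\subsection{Large and small variables.}

The next lemma will be used only in the convergent case. For a signature $\nu$ with at least $m$ parts, let $\nu^\hi$ consist of its first $m$ parts and $\nu^\lo$ of the rest.

\begin{lem}\label{lem:cut}
There is a constant $A=A(q,t)\ge1$ with the following property. Let $X=(x_1,\ldots,x_m)$ and $Y=(y_1,\ldots,y_l)$ satisfy $0<y_j<x_i$ for all $i,j$, and let $\nu\in\GT_{m+l}$. Then $P_{\nu/\nu^\hi}(Y)=P_{\nu^\lo}(Y)$, and
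\begin{equation}\label{eq:cut1}
P_{\nu^\hi}(X)P_{\nu^\lo}(Y)\le P_\nu(X,Y)\le\Pi(Y;X^{-1})^AP_{\nu^\hi}(X)P_{\nu^\lo}(Y).
\end{equation}
Moreover, if $l\ge1$ and $Y'=(y_1,\ldots,y_{l-1})$, then
\begin{equation}\label{eq:cut2}
\sum_{\kappa:\ \kappa^\hi\ne\nu^\hi}P_{\nu/\kappa}(y_l)P_\kappa(X,Y')\le A\big(\Pi(y_l;X^{-1})-1\big)\Pi(Y;X^{-1})^AP_\nu(X,Y).
\end{equation}
\end{lem}

\begin{proof}
Let $\kappa\prec\nu$ and split the product \eqref{eq:psi} for $\psi_{\nu/\kappa}$ into three parts. The factors with $i>m$ give $\psi_{\nu^\lo/\kappa^\lo}$. Those with $j<m$ give $\psi_{\nu^\hi/(\kappa_1,\ldots,\kappa_{m-1})}$. Those with $i\le m\le j$ have product between $c$ and $C$, by \eqref{eq:f}. In addition, the $(i,j)$ factor equals $1$ whenever $\kappa_i=\nu_i$. Comparing with \eqref{eq:chi}, we obtain $A\ge1$ such that
\begin{equation}\label{eq:split}
\psi_{\nu/\kappa}\le A\,\chi_{\nu^\hi/\kappa^\hi}\,\psi_{\nu^\lo/\kappa^\lo},\qquad\text{and}\qquad\psi_{\nu/\kappa}=\psi_{\nu^\lo/\kappa^\lo}\ \text{ if }\kappa^\hi=\nu^\hi .
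\end{equation}
Along an interlacing chain from $\nu$ down to $\nu^\hi$, the first $m$ parts are constant. So \eqref{eq:split} gives $P_{\nu/\nu^\hi}(Y)=P_{\nu^\lo}(Y)$, and with it the lower bound in \eqref{eq:cut1}.

We prove the upper bound by induction on $l$, the case $l=0$ being trivial. Write
\[
P_\nu(X,Y)=\sum_\kappa P_{\nu/\kappa}(y_l)P_\kappa(X,Y'),
\]
and apply the inductive hypothesis to $P_\kappa(X,Y')$. Put $K=\Pi(Y';X^{-1})^AP_{\nu^\hi}(X)P_{\nu^\lo}(Y)$. By \eqref{eq:split}, the terms with $\kappa^\hi=\nu^\hi$ sum to at most $K$. By \eqref{eq:split} and \eqref{eq:pieri}, the other terms sum to at most $A(\Pi(y_l;X^{-1})-1)K$. The inequality $1+A(z-1)\le z^A$ for $z\ge1$ completes the induction. The bound on the other terms, together with the lower bound in \eqref{eq:cut1}, gives \eqref{eq:cut2}.
\end{proof}

\section{Coherent systems and multiplicativity}\label{sec:mult}

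\subsection{Generating functions and tails.}\label{subsec:gen}

For a coherent system $M$ and a finite set $S$, let
\[
G_S(x_S)=\sum_{\lambda\in\GT_S}M_S(\lambda)\frac{P_\lambda(x_S)}{P_\lambda(a_S)},\qquad G_n=G_{[n]}.
\]
This is a symmetric Laurent series with nonnegative coefficients. Let $r$ be the geometric mean of the $a_j$, $j\in S$. By symmetry and the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:amgm}
P_\lambda(r,\ldots,r)\le P_\lambda(a_S).
\end{equation}
So the series converges uniformly on the torus of radius $r$, and it determines $M_S$ by orthogonality. It follows that coherent systems correspond to sequences of $P$-positive series $G_n$ with
\[
G_n(a_1,\ldots,a_n)=1,\qquad G_{n+1}(x_1,\ldots,x_n,a_{n+1})=G_n(x_1,\ldots,x_n).
\]
We call $M$ \emph{multiplicative} if \eqref{eq:mult} holds for some Laurent series $\Phi$ with nonnegative coefficients that converges at every $a_j$.

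To \emph{remove} the index $j$ from $\lambda\in\GT_S$ means to sample from $L^S_{S\setminus\{j\}}(\lambda,\cdot)$. Let $w_j$ be the amount by which the sum of the parts drops in this step. If all the indices are removed from $\lambda$, in any order, then
\begin{equation}\label{eq:w}
\E\prod_{j\in S}(x_j/a_j)^{w_j}=\frac{P_\lambda(x_S)}{P_\lambda(a_S)}.
\end{equation}
In particular, the joint law of the $w_j$ does not depend on the order. If we remove $i$ and then $j$, then conditionally on the first signature $\nu$ and the last signature $\sigma$, the middle one has law $\mathsf p_{\nu,\sigma,u}$ with $u=a_j/a_i$.

Given increasing finite sets $S_n$, a coherent system defines a Markov chain with marginals $M_{S_n}$ and backward transitions $L^{S_{n+1}}_{S_n}$. Conditioning on a tail event, or on the whole tail $\sigma$-algebra, does not change the backward transitions, and so gives a coherent system for the weights indexed by $\bigcup_n S_n$. Hence if the $S_n$ exhaust all indices and $M$ is extreme, the tail is trivial.

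Every coherent system is a mixture of extreme ones \cite[Theorem 9.2]{Ols03}. If an extreme system is written as a mixture of coherent systems, then almost all of them are equal to it.

The goal of this section is the following statement.

\begin{prop}\label{prop:mult}
If \eqref{eq:series} diverges, then every extreme coherent system is multiplicative.
\end{prop}

\subsection{Exchanging two weights.}

Let $M$ be coherent, and put $S_n=\{2,\ldots,n\}$. For $r\in\Z$, let $M^{(r)}_{S_n}$ be the sub-probability measure whose generating function is $a_1^r$ times the coefficient of $x_1^r$ in $G_n$. If $\eta$ is obtained by removing the index $1$ from $\lambda\sim M_n$, this measure is the law of $\eta$ on the event $\{w_1=r\}$. For each $r$, these measures are consistent under the links $L^{S_{n+1}}_{S_n}$, and their sum over $r$ is $M_{S_n}$.

We may therefore construct, on one probability space, an integer $w_1$ and a chain $(\eta^n)_{n\ge2}$ such that
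\[
\Pr(w_1=r,\ \eta^n=\eta)=M^{(r)}_{S_n}(\eta),
\]
and such that, given $w_1$, the chain has backward transitions $L^{S_{n+1}}_{S_n}$. Put $w_j=|\eta^j|-|\eta^{j-1}|$ for $j\ge2$, with $|\eta^1|=0$. Then $G_n=\E\prod_{j\le n}(x_j/a_j)^{w_j}$. Let $\T$ be the tail $\sigma$-algebra of $(\eta^n)$.

In the next two lemmas we assume that
\begin{equation}\label{eq:hyp}
a_1=a_2=y,\qquad\sum_n\eps(a_n)=\infty,\qquad V:=\E(w_1-w_2)^2<\infty .
\end{equation}

\begin{lem}\label{lem:key}
Assume \eqref{eq:hyp}. Let $B\in\T$ and $h_n(\eta)=\Pr(B\mid\eta^n=\eta)$. Let $\lambda\sim M_n$, and obtain $\eta$ and then $\kappa$ by removing the indices $1$ and $2$. Then
\[
\liminf_{n\to\infty}\ \E\Var\big(h_n(\eta)\mid\lambda,\kappa\big)=0 .
\]
\end{lem}

\begin{proof}
By the Markov property, $h_n(\eta^n)$ is a martingale with values in $[0,1]$. Hence the numbers
\[
\Delta_n=\E\big(h_n(\eta^n)-h_{n-1}(\eta^{n-1})\big)^2
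\]
are summable.

Fix $n\ge4$ and put $u=a_n/y$. Starting from $\lambda\sim M_n$, remove the indices $1,n,2$ in this order, obtaining $\eta,\kappa',\pi$. Then sample $\kappa$ from $\mathsf p_{\eta,\pi,u}$, independently of everything else given $(\eta,\pi)$. With this coupling:
\begin{itemize}
\item $(\lambda,\eta,\kappa)$ has the law in the statement, and $(\eta,\kappa')$ has the law of $(\eta^n,\eta^{n-1})$;
\item given $(\lambda,\kappa')$, the law of $\eta$ is $\mathsf p_{\lambda,\kappa',u}$, and given $(\lambda,\kappa)$ it is $\mathsf p_{\lambda,\kappa,1}$;
\item given $(\lambda,\eta,\pi)$, the signatures $\kappa$ and $\kappa'$ are independent and range over the same box, and $\kappa'$ has law $\mathsf p_{\eta,\pi,1/u}$.
\end{itemize}
Let $D_n$ be the quantity \eqref{eq:D} for $\mathsf p_{\lambda,\kappa',u}$, evaluated at $\eta$. Let $\ell_n=\sum_i(|I_i|-1)$, computed for the box of $\mathsf p_{\lambda,\kappa,1}$.

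\emph{Step 1: $D_n$ and $\ell_n$ have bounded expectations.} The pair $(|\lambda|-|\eta|,\ |\kappa'|-|\pi|)$ has the law of $(w_1,w_2)$, and its two entries are independent given $(\lambda,\kappa')$. Hence $\E\Var(|\eta|\mid\lambda,\kappa')\le V$. Also, $|\lambda|+|\kappa|-2|\eta|$ has the law of $w_1-w_2$, so $\E\Var(|\eta|\mid\lambda,\kappa)\le V/4$. Lemmas~\ref{lem:var} and~\ref{lem:dir} give
\begin{equation}\label{eq:tight}
\E D_n\le1+CV,\qquad\E\ell_n\le CV .
\end{equation}

\emph{Step 2: a lower bound for $\Delta_n$.} Let $\delta_i=(h_n(\eta+\be_i)-h_n(\eta))^2$ if $\eta_i<\lambda_i$, and $\delta_i=0$ otherwise. This is a function of $(\lambda,\eta)$. Since $h_{n-1}(\kappa')$ is a function of $\kappa'$, we have $\Delta_n\ge\E\Var(h_n(\eta)\mid\lambda,\kappa')$. So \eqref{eq:dir} gives
\begin{equation}\label{eq:step2}
\Delta_n\ge c\,u_+\sum_i\E\big[\delta_i\,D_n^{-1}\one(\eta_i<\kappa'_{i-1})\big].
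\end{equation}
We claim that $\kappa'$ can be replaced by $\kappa$ in the indicator at the cost of a factor $cu_-$:
\begin{equation}\label{eq:harnack}
\E\big[D_n^{-1}\one(\eta_i<\kappa'_{i-1})\,\big|\,\lambda,\eta,\pi\big]\ge c\,u_-\,\E\big[D_n^{-1}\one(\eta_i<\kappa_{i-1})\,\big|\,\lambda,\eta,\pi\big].
\end{equation}
For $i=1$ both indicators equal $1$. For $i\ge2$, let $I$ be the common range of $\kappa_{i-1}$ and $\kappa'_{i-1}$ given $(\eta,\pi)$, and note that $\min I\ge\eta_i$. If $\max I=\eta_i$, the right side of \eqref{eq:harnack} vanishes.

Otherwise, condition also on the coordinates of $\kappa'$ other than $\kappa'_{i-1}$. By Lemma~\ref{lem:local}, applied with ratio $1/u$, the event $\kappa'_{i-1}>\eta_i$ has conditional probability at least $cu_-$. Changing $\kappa'_{i-1}$ affects only two interval endpoints in \eqref{eq:D}. It therefore changes $D_n$ by at most $2$, and hence by a factor of at most $3$. So the left side of \eqref{eq:harnack} is at least $cu_-\E[D_n^{-1}\mid\lambda,\eta,\pi]$, which proves the claim.

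Put $\Gamma_n=\sum_i\delta_i\one(\eta_i<\kappa_{i-1})$. Combining \eqref{eq:step2} and \eqref{eq:harnack}, and using $u_+u_-=\eps(u)\ge\eps(y)\eps(a_n)$, we get
\begin{equation}\label{eq:main}
\Delta_n\ge c\,\eps(y)\,\eps(a_n)\,\E[\Gamma_n/D_n].
\end{equation}

\emph{Step 3: conclusion.} Since $\sum_n\Delta_n<\infty$ and $\sum_n\eps(a_n)=\infty$, \eqref{eq:main} gives a subsequence along which $\E[\Gamma_n/D_n]\to0$. By \eqref{eq:tight}, $\Gamma_n\to0$ in probability along it.

Fix $K$. The event $\{\ell_n\le K\}$ depends only on $(\lambda,\kappa)$. On this event the box of $\mathsf p_{\lambda,\kappa,1}$ has at most $2^K$ points. By Lemma~\ref{lem:local}, each of them has probability bounded below in terms of $K,q,t$. Any two of them are joined by at most $K$ unit steps inside the box, and $\Gamma_n$ is the sum of the squared increments of $h_n$ along the upward steps from $\eta$. Hence on this event
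\[
\Var(h_n(\eta)\mid\lambda,\kappa)\le C_K\,\E[\Gamma_n\mid\lambda,\kappa].
\]
It follows that
\[
\E\Var(h_n(\eta)\mid\lambda,\kappa)\le CV/K+C_K\,\E[\Gamma_n\one(\ell_n\le K)].
\]
Since $\Gamma_n\le\ell_n$, the last term tends to $0$ along the subsequence. Letting $K\to\infty$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:mixture}
Under \eqref{eq:hyp}, $M$ is a mixture of multiplicative coherent systems.
\end{lem}

\begin{proof}
First, $w_1$ is independent of the chain $(\eta^n)$ given $\T$. Indeed, let $F$ be an event determined by $\eta^2,\ldots,\eta^k$, and let $B\in\T$. For $n\ge k$,
\[
\Pr(F\cap B\cap\{w_1=r\})=\E\big[\Pr(F\mid\eta^n,\eta^{n+1},\ldots)\,\one_B\,\one(w_1=r)\big],
\]
and the conditional probability converges to $\Pr(F\mid\T)$ as $n\to\infty$.

Next we show that the conditional law of $(w_1,\ldots,w_k)$ given $\T$ is symmetric in its first two coordinates. Let $F=\{w_1=r_1,\ldots,w_k=r_k\}$ and $B\in\T$. By martingale convergence,
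\[
\Pr(B\cap F)=\lim_n\E[h_n(\eta^n)\one_F].
\]
By \eqref{eq:w}, this expectation can be computed by starting from $\lambda\sim M_n$ and removing the indices in the order $1,2,\ldots,n$. Let $\eta$ and $\kappa$ be the results of the first two removals. Along the subsequence of Lemma~\ref{lem:key}, we may replace $h_n(\eta)$ by $\E[h_n(\eta)\mid\lambda,\kappa]$ without changing the limit. Given $(\lambda,\kappa)$, the pair $(w_1,w_2)$ is independent of $w_3,\ldots,w_k$, and its law is symmetric because $P_{\lambda/\kappa}(x_1,x_2)$ is symmetric and $a_1=a_2$. So $\Pr(B\cap F)$ is symmetric in $r_1,r_2$.

Now define the random series
\[
\Phi(x)=\E\big[(x/y)^{w_1}\mid\T\big],\qquad \hat G_k(x_2,\ldots,x_k)=\E\Big[\prod_{j=2}^k(x_j/a_j)^{w_j}\,\Big|\,\T\Big].
\]
Almost surely the $\hat G_k$ are the generating functions of a coherent system for $(a_2,a_3,\ldots)$, so they are symmetric and $P$-positive. By the two previous paragraphs, $G_k=\E[\Phi(x_1)\hat G_k]$, and $\Phi(x_1)\hat G_k(x_2,\ldots,x_k)$ is symmetric in $x_1,x_2$. Setting $x_1=y$ in this symmetry gives
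\[
\hat G_k(x_2,x_3,\ldots,x_k)=\Phi(x_2)\,\hat G_k(y,x_3,\ldots,x_k).
\]
Since $\hat G_k$ is symmetric and equals $1$ at $(a_2,\ldots,a_k)$, it follows that $\Phi(a_j)<\infty$ and $\hat G_k=\prod_{j=2}^k\Phi(x_j)/\Phi(a_j)$. As this holds for every $k$, almost surely $\Phi$ defines a multiplicative coherent system for $(a_1,a_2,\ldots)$. Finally, $G_k=\E\prod_{j\le k}\Phi(x_j)/\Phi(a_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
Let $M$ be extreme. Suppose first that all weights are equal. After shifting the indices, each $M^{(r)}$ is a multiple of a coherent system on the same graph, and $M=\sum_rM^{(r)}$. By extremality, $M^{(r)}=\Pr(w_1=r)M$. This says that $G_{n+1}(x_1,\ldots,x_{n+1})=G_1(x_1)G_n(x_2,\ldots,x_{n+1})$, so $M$ is multiplicative.

Otherwise, reorder the weights so that $a_1\ne a_2$. Put $y=\sqrt{a_1a_2}$ and $\tilde a=(y,y,a_3,a_4,\ldots)$. By \eqref{eq:amgm}, $Z=G_2(y,y)$ lies in $(0,1]$. So the series $G_n/Z$, $n\ge2$, define a coherent system for $\tilde a$. For this system and $\theta=\sqrt{a_1/a_2}\neq1$,
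\[
\E\,\theta^{\pm(w_1-w_2)}=G_2(a_1,a_2)/Z=1/Z .
\]
Hence \eqref{eq:hyp} holds. Lemma~\ref{lem:mixture} gives a random $\Phi$ with $G_n=Z\,\E\prod_{j\le n}\Phi(x_j)/\Phi(\tilde a_j)$ for $n\ge2$.

The random variable $R=Z\Phi(a_1)\Phi(a_2)/\Phi(y)^2$ has expectation $G_2(a_1,a_2)=1$, and so is finite almost surely. Therefore
\[
G_n=\E\Big[R\prod_{j\le n}\frac{\Phi(x_j)}{\Phi(a_j)}\Big].
\]
This expresses $M$ as a mixture of multiplicative coherent systems for $a$. Since $M$ is extreme, it is one of them.
\end{proof}

\section{The boundary in the divergent case}\label{sec:div}

\subsection{Two-sided positive series.}

The next result extends Theorem~\ref{thm:matveev} to Laurent series. For $q=t$ it is Edrei's theorem \cite{Edr}.

\begin{prop}\label{prop:edrei}
Let $\Phi(x)=\sum_{k\in\Z}c_kx^k$ be a nonzero series with nonnegative coefficients that converges at every $a_j$. Then $\prod_{i=1}^n\Phi(x_i)$ is $P$-positive for all $n$ if and only if $\Phi$ is a positive multiple of \eqref{eq:Phi} for some $(d,\omega^+,\omega^-)\in\Omega(a)$. These parameters are unique.
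\end{prop}

\begin{proof}
The series \eqref{eq:Phi} converges for $\alpha_1^-<x<1/\alpha_1^+$, and its products are $P$-positive by the discussion after Theorem~\ref{thm:matveev}. For uniqueness, take a circle of radius slightly less than $a_1$. By \eqref{eq:Omega}, $d$ is the winding number of $\Phi$ on this circle. The series $\log H_{\omega^+}(x)$ and $\log H_{\omega^-}(1/x)$ are the positive and negative parts of the Laurent expansion of $\log(x^{-d}\Phi)$ there, and they determine $\omega^\pm$.

Now assume that all the products are $P$-positive. By \eqref{eq:symm} and homogeneity, this property survives multiplying $\Phi$ by a power of $x$, rescaling $x$, and inverting $x$.

\emph{Step 1: $\Phi$ is holomorphic in an annulus.} We may assume $c_0=1$. By \eqref{eq:psi}, the coefficient of $x_1^kx_2^l$ in $P_{(\lambda_1,\lambda_2)}$ lies in $[c,C]$ if $k+l=|\lambda|$ and $\lambda_2\le k\le\lambda_1$, and is zero otherwise. So positivity for $n=2$ gives
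\[
c_{k+l}=c_{k+l}c_0\le Cc_kc_l\qquad\text{if }k,l\ge0\text{ or }k,l\le0 .
\]
Suppose that $\Phi$ converges at $y>0$. The sequence $Cc_ky^k$ is submultiplicative on each half-line and tends to $0$, so it decays exponentially. Hence $\Phi$ converges in an open annulus $\mathcal A$ containing all the $a_j$.

\emph{Step 2: factorization.} Choose a circle $|x|=r$ in $\mathcal A$ on which $\Phi$ has no zeros, and rescale so that $r=1$. After dividing by a positive constant and by $x^d$, where $d$ is the winding number, we have
\[
\Phi(x)=\exp\Big(\sum_{k\ge1}u_k^+x^k+\sum_{k\ge1}u_k^-x^{-k}\Big)
\]
near the unit circle. The $u_k^\pm$ decay exponentially, and they are real because $\Phi(\bar x)=\overline{\Phi(x)}$ and $\Phi(1)>0$. Put $E^\pm=\exp(\sum_ku_k^\pm p_k)$, and define a specialization $\rho$ by
\[
p_k(\rho)=k\frac{1-q^k}{1-t^k}u_k^+ .
\]

\emph{Step 3: $\rho$ is positive.} Fix a partition $\lambda$ and let $n\ge\len(\lambda)$. On the unit torus, $\prod_i\Phi(x_i)=E^+\overline{E^-}$. Its expansion in Macdonald polynomials has nonnegative coefficients and converges uniformly there. Therefore
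\[
0\le\langle E^+\overline{E^-},P_\lambda\rangle_n=\langle E^+,E^-P_\lambda\rangle_n .
\]
Write $E^+=\sum_\nu b_\nu P_\nu$ and $E^-P_\lambda=\sum_\nu b'_\nu P_\nu$, with sums over partitions. In $n$ variables both series converge uniformly on the torus when summed degree by degree. So \eqref{eq:norm} gives
\begin{equation}\label{eq:szego}
0\le\sum_\nu b_\nu b_\nu'\langle P_\nu,P_\nu\rangle N_n(\nu).
\end{equation}
Computing in the power sum basis, we find
\[
\|E^\pm\|^2=\exp\Big(\sum_kk\frac{1-q^k}{1-t^k}(u_k^\pm)^2\Big)<\infty .
\]
Multiplying $E^-$ by a monomial in the $p_k$ changes only finitely many factors in this computation, so $\|E^-P_\lambda\|<\infty$ as well. By the Cauchy--Schwarz inequality and dominated convergence, the sum in \eqref{eq:szego} tends to $\langle E^+,E^-P_\lambda\rangle$ as $n\to\infty$. Since $\langle E^+,g\rangle=g(\rho)$ for $g\in\Lambda$, this limit equals
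\[
P_\lambda(\rho)\exp\Big(\sum_ku_k^-p_k(\rho)\Big).
\]
Hence $P_\lambda(\rho)\ge0$ for all $\lambda$. By Theorem~\ref{thm:matveev}, $\exp(\sum_ku_k^+x^k)=H_{\omega^+}(x)$ for a Thoma triple $\omega^+$, and $\alpha_1^+,\beta_1^+<1$ because the $u_k^+$ decay exponentially. The same argument applied to $\Phi(1/x)$ gives $\omega^-$.

\emph{Step 4: the constraints.} Undo the rescaling. By analytic continuation, $\Phi$ is a positive multiple of \eqref{eq:Phi} throughout $\mathcal A$, with $\alpha_1^+,\beta_1^+<1/r$ and $\alpha_1^-,\beta_1^-<r$. If $\alpha_1^+>0$, then \eqref{eq:Phi} has a pole at $1/\alpha_1^+>r$, since no factor of the numerator vanishes there. This point lies outside $\mathcal A$, so $a_j<1/\alpha_1^+$ for all $j$. In the same way, $\alpha_1^-<a_j$. Finally, we move finitely many linear factors between $H_{\omega^+}$ and $H_{\omega^-}$, changing $d$ accordingly, to obtain the last two conditions in \eqref{eq:Omega}.
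\end{proof}

\subsection{Classifying the boundary.}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
By Proposition~\ref{prop:edrei} and Section~\ref{subsec:gen}, formulas \eqref{eq:mult} and \eqref{eq:Phi} give a bijection between $\Omega(a)$ and the multiplicative coherent systems. By Proposition~\ref{prop:mult}, all extreme systems are among these. It remains to show that each multiplicative system is extreme.

Let $M$ be multiplicative with series $\Phi$, and write it as a mixture of extreme systems. These are multiplicative, with a random series $\Phi'$. Let $b_k$ and $b_k'$ be the coefficients of $x^k$ in $\Phi/\sqrt{\Phi(a_1)\Phi(a_2)}$ and $\Phi'/\sqrt{\Phi'(a_1)\Phi'(a_2)}$. Comparing coefficients in $G_2$ gives $\E[b_k'b_l']=b_kb_l$ for all $k,l$. Therefore
\[
\E(b_k'b_l-b_l'b_k)^2=0 .
\]
So $\Phi'$ is almost surely proportional to $\Phi$, and $M$ coincides with an extreme system.
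\end{proof}

\section{The boundary in the convergent case}\label{sec:conv}

We now assume that \eqref{eq:series} converges and use the notation of Section~\ref{subsec:conv}. All sets $S,T,W$ below are finite intervals in $J$. With our labelling of parts, removing the largest index of $S$ can only lower the remaining parts, and removing the smallest index can only raise them. By \eqref{eq:symm}, these two operations are interchanged by the reflection $a_j\mapsto1/a_{1-j}$, $\lambda_j\mapsto-\lambda_{1-j}$.

Call $W$ \emph{admissible} if $\Psi(W)<\infty$. For $m,m+1\in J$, the sum $\Psi_m$ is finite exactly when $a_m>a_{m+1}$. So there are admissible intervals increasing to $J$.

\subsection{Limits of coherent systems.}

\begin{lem}\label{lem:window}
Let $W$ be admissible, $W\subset S$, and $\nu\in\GT_S$.
\begin{enumerate}
\item[(a)] $L^S_W(\nu,\nu|_W)\ge e^{-C\Psi(W)}$.
\item[(b)] If $\lambda\sim L^S_W(\nu,\cdot)$, then $\sum_{i\in W}|\lambda_i-\nu_i|$ is tight, uniformly in $S$ and $\nu$.
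\item[(c)] There is a constant $C_W$, independent of $S,T,\nu$, such that for $W\subset T\subset S$,
\[
L^S_T\big(\nu,\{\lambda:\lambda|_W\ne\nu|_W\}\big)\le C_W\sum_{j\in S\setminus T}\eps(a_j).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $W=[k,l]$. We first remove the indices above $l$ and then those below $k$. By reflection, it is enough to treat the first stage. Let $X=(a_j)_{j\in S,\,j\le l}$ and $Y=(a_j)_{j\in S,\,j>l}$. Split $\nu$ accordingly into $\nu^\hi$ and $\nu^\lo$, and let $\kappa\le\nu^\hi$ be the result of the first stage.

By Lemma~\ref{lem:cut} and \eqref{eq:Pi}, $\Pr(\kappa=\nu^\hi)\ge\Pi(Y;X^{-1})^{-A}\ge e^{-C\Psi_l}$. This gives (a).

For (b) we may assume $Y$ is nonempty. Fix $1<s<a_l/a_{l+1}$. By homogeneity and \eqref{eq:cut1},
\[
\E\,s^{|\nu^\hi|-|\kappa|}=\frac{P_\nu(X,sY)}{s^{|\nu^\lo|}P_\nu(X,Y)}\le\Pi(sY;X^{-1})^A .
\]
By \eqref{eq:Pi}, the right side is bounded independently of $S$ and $\nu$.

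For (c), remove the indices of $S\setminus T$ one at a time from the ends. Consider the removal of the largest remaining index $j>l$. By \eqref{eq:cut2} and \eqref{eq:Pi}, the probability that it changes a part with label at most $l$ is bounded by a constant depending on $W$ times
\[
\sum_{i\in J,\ i\le l}\frac{a_j}{a_i-a_j}\le\frac{a_j}{1-a_{l+1}/a_l}\sum_{i\in J,\ i\le l}\frac1{a_i}.
\]
Since $a_j\le a_l$, this is at most $C_W\eps(a_j)$. Summing over $j$ gives (c).
\end{proof}

\begin{lem}\label{lem:compact}
Let $\mu\in\GT_J$ and $S_n\uparrow J$. Along a subsequence, the measures $L^{S_n}_T(\mu|_{S_n},\cdot)$ converge for every $T$, and their limits form a coherent system with limit $\mu$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:window}(b) and a diagonal argument, along a subsequence these measures converge in total variation for every admissible $T$. Applying links, they converge for every $T$, and the limits are coherent. The bound in Lemma~\ref{lem:window}(c) passes to the limit and shows that this system has limit $\mu$.
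\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}(1)]
Let $M$ be coherent. Take $S_n\uparrow J$, and let $(\lambda^n)$ be the associated chain. By Lemma~\ref{lem:window}(c) and the Borel--Cantelli lemma, each part $\lambda^n_i$ is almost surely eventually equal to some integer $\mu_i$. The random sequence $\mu\in\GT_J$ is tail measurable, so it is deterministic if $M$ is extreme. In that case Lemma~\ref{lem:window}(c) gives
\[
M_T\{\lambda:\lambda|_W\ne\mu|_W\}\le C_W\sum_{j\in J\setminus T}\eps(a_j)
\]
for admissible $W\subset T$. So $M$ has limit $\mu$.

Conversely, given $\mu$, Lemma~\ref{lem:compact} provides a coherent system with limit $\mu$. Decompose it into extreme systems. Each component has some limit, and by dominated convergence almost all of them have limit $\mu$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Consider the multiplicative system with $\Phi(x)=1+x$. Its signatures have the form $(1,\ldots,1,0,\ldots,0)$, and the $w_j$ are independent Bernoulli variables with means $a_j/(1+a_j)$. When \eqref{eq:series} converges, the position of the last $1$ converges to the nondegenerate random variable $\sum_{j\ge1}w_j-\sum_{j\le0}(1-w_j)$, with sums over $j\in J$. So this system is not extreme, and the conclusion of Theorem~\ref{thm:div} fails.
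\end{rmk}

\subsection{Uniqueness.}

\begin{proof}[Proof of Theorem~\ref{thm:conv}(2)]
It suffices to show that there is at most one extreme system with a given limit $\mu$. Indeed, every coherent system with limit $\mu$ is then equal to it, by the decomposition argument just given, and \eqref{eq:limit} follows from Lemma~\ref{lem:compact}.

\emph{Separated weights.} Choose $W_n\uparrow J$ with $\Psi(W_n)$ bounded. Passing to a subsequence, we may assume that $L^{W_n}_T(\mu|_{W_n},\cdot)\to M^*_T$ for all $T$, where $M^*$ is coherent. Let $M$ be extreme with limit $\mu$. By Lemma~\ref{lem:window}(a), there is $\delta\in(0,1)$, independent of $n$, such that for all $S\supset W_n$,
\[
M_{W_n}(\mu|_{W_n})\ge\delta\,M_S\{\nu:\nu|_{W_n}=\mu|_{W_n}\}.
\]
Letting $S\uparrow J$ gives $M_{W_n}(\mu|_{W_n})\ge\delta$. Hence $M_T\ge\delta L^{W_n}_T(\mu|_{W_n},\cdot)$ for $T\subset W_n$, and in the limit $M\ge\delta M^*$. By extremality $M=M^*$, and $M^*$ was chosen independently of $M$.

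\emph{The case $q=t$.} Here all $\psi_{\lambda/\kappa}$ equal $1$. Order signatures coordinatewise, and write $\preceq$ for stochastic domination. The links are then monotone: if $\nu\le\tilde\nu$, then $L^S_T(\nu,\cdot)\preceq L^S_T(\tilde\nu,\cdot)$. This is the standard monotone coupling. Consider the dynamics on Gelfand--Tsetlin patterns with a fixed top row that resamples one entry at a time. Each entry is drawn from a geometric law restricted to an interval whose endpoints increase with the neighbouring entries. So two copies of the dynamics can be coupled to preserve the order.

Let $T\subset W\subset S$, with $W=[k,l]$ admissible, and let $\nu\in\GT_S$. Put $S'=\{j\in S:j\ge k\}$ and $Y=(a_j)_{j\in S,\,j>l}$. Removing the indices below $k$ only raises parts. So for all large $N$,
\begin{equation}\label{eq:sandwich}
L^S_T(\nu,\cdot)\succeq L^{S'}_T(\nu|_{S'},\cdot)\succeq L^{S'}_T\big((\nu|_W,-N,\ldots,-N),\cdot\big).
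\end{equation}
When the indices above $l$ are removed from $(\nu|_W,-N,\ldots,-N)$, the parts equal to $-N$ cannot move. The parts labelled by $W$ go through the steps of the Pieri rule \eqref{eq:pieri}, subject to staying at least $-N$. By monotone convergence, as $N\to\infty$ the last measure in \eqref{eq:sandwich} tends to the measure with generating function
\[
G(x_T)\,\frac{\Pi(Y;x_T^{-1})}{\Pi(Y;a_T^{-1})},
\]
where $G$ is the generating function of $L^W_T(\nu|_W,\cdot)$. By \eqref{eq:pieri}, this measure is pointwise at least $\Pi(Y;a_T^{-1})^{-1}L^W_T(\nu|_W,\cdot)$. By \eqref{eq:Pi}, for fixed $T$ the factor $\Pi(Y;a_T^{-1})$ tends to $1$ as $W\uparrow J$, uniformly in $S$.

Together with the reflected bound, this shows that for every increasing $g:\GT_T\to[0,1]$,
\[
\big|(L^S_Tg)(\nu)-(L^W_Tg)(\nu|_W)\big|\le\delta_W ,
\]
where $\delta_W\to0$ as $W\uparrow J$ and $\delta_W$ does not depend on $S$ or $\nu$. If $M$ has limit $\mu$, integrate this inequality against $M_S$ and let $S\uparrow J$. We obtain
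\[
\Big|\sum_\lambda M_T(\lambda)g(\lambda)-(L^W_Tg)(\mu|_W)\Big|\le\delta_W .
\]
Letting $W\uparrow J$, we see that $\mu$ determines the $M_T$-expectation of every such $g$. These expectations determine $M_T$, so $M$ is determined by $\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCRT} R. F. Barber, E. J. Cand\`es, A. Ramdas and R. J. Tibshirani, \emph{De Finetti's theorem and related results for infinite weighted exchangeable sequences}, arXiv:2304.03927.

\bibitem{BC} A. Borodin and I. Corwin, \emph{Macdonald processes}, Probab. Theory Related Fields 158 (2014), 225--400.

\bibitem{Boy} R. P. Boyer, \emph{Infinite traces of AF-algebras and characters of $U(\infty)$}, J. Operator Theory 9 (1983), 205--236.

\bibitem{BD} D. Bump and P. Diaconis, \emph{Toeplitz minors}, J. Combin. Theory Ser. A 97 (2002), 252--271.

\bibitem{Cue} C. Cuenca, \emph{Asymptotic formulas for Macdonald polynomials and the boundary of the $(q,t)$-Gelfand--Tsetlin graph}, SIGMA 14 (2018), 001.

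\bibitem{CG} C. Cuenca and V. Gorin, \emph{$q$-deformed character theory for infinite-dimensional symplectic and orthogonal groups}, Selecta Math. 26 (2020); arXiv:1812.06523.

\bibitem{Edr} A. Edrei, \emph{On the generating function of a doubly infinite, totally positive sequence}, Trans. Amer. Math. Soc. 74 (1953), 367--383.

\bibitem{Gor12} V. Gorin, \emph{The $q$-Gelfand--Tsetlin graph, Gibbs measures and $q$-Toeplitz matrices}, Adv. Math. 229 (2012), 201--266.

\bibitem{Gor26} V. Gorin, \emph{A law of large numbers for Macdonald coherent measures}, arXiv:2609.14217.

\bibitem{Lau} S. L. Lauritzen, \emph{Extremal Families and Systems of Sufficient Statistics}, Lecture Notes in Statistics 49, Springer, 1988.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Mat} K. Matveev, \emph{Macdonald-positive specializations of the algebra of symmetric functions: proof of the Kerov conjecture}, Ann. of Math. 189 (2019), 277--316.

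\bibitem{OO} A. Okounkov and G. Olshanski, \emph{Asymptotics of Jack polynomials as the number of variables goes to infinity}, Int. Math. Res. Not. 1998, no. 13, 641--682.

\bibitem{Ols03} G. Olshanski, \emph{The problem of harmonic analysis on the infinite-dimensional unitary group}, J. Funct. Anal. 205 (2003), 464--524.

\bibitem{Ols21} G. Olshanski, \emph{Macdonald polynomials and extended Gelfand--Tsetlin graph}, Selecta Math. 27 (2021); arXiv:2007.06261.

\bibitem{PS} L. Petrov and A. Saenz, \emph{Mapping TASEP back in time}, arXiv:1907.09155.

\bibitem{TW} C. A. Tracy and H. Widom, \emph{On the limit of some Toeplitz-like determinants}, SIAM J. Matrix Anal. Appl. 23 (2002), 1194--1196.

\bibitem{VP} R. Van Peski, \emph{Hall--Littlewood polynomials, boundaries, and $p$-adic random matrices}, arXiv:2112.02147.

\bibitem{VK} A. M. Vershik and S. V. Kerov, \emph{Characters and factor representations of the infinite unitary group}, Soviet Math. Dokl. 26 (1982), 570--574.

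\bibitem{Voi} D. Voiculescu, \emph{Repr\'esentations factorielles de type $\mathrm{II}_1$ de $U(\infty)$}, J. Math. Pures Appl. 55 (1976), 1--20.

\end{thebibliography}

\end{document}
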